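\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Abar}{\overline{\mathcal A}}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Mct}{\mathcal M^{\mathrm{ct}}}
\newcommand{\Ub}{\overline{U}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\Ho}{\mathsf{H}}
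\newcommand{\Hp}{\mathsf{H}_{\mathrm{pure}}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\taut}{\mathsf{taut}}
\newcommand{\Tor}{\mathsf{Tor}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\pr}{pr}

\title{The homomorphism property for $\mathcal A_g$\\ beyond numerical equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The homomorphism conjecture for $\A_g$ is equivalent to the numerical triviality, on a toroidal compactification, of the cycles $\lambda_g\cdot(\alpha-\taut(\alpha))$ for $\alpha\in\CH^*(\A_g)$. We study these cycles modulo Abel-Jacobi equivalence and modulo rational equivalence, on all fiber powers $\X_g^s$ of the universal family and at all levels.

We prove a decomposition of the diagonal for $\lambda_g$ in Deligne cohomology. All of the above cycles are therefore homologically trivial and have zero Abel-Jacobi invariant. In particular, tautological projection is multiplicative on every $\X_g^s$. Modulo rational equivalence, we prove that the ideal generated by $\lambda_g$ is independent of the level and is fixed pointwise by Hecke correspondences. We also prove that, for every Noether-Lefschetz class $\alpha$ in every genus, the Torelli pullback of $\lambda_g\cdot(\alpha-\taut(\alpha))$ is zero in $\CH^*(\Mbar_g)$. The main tool is a theorem which moves $\lambda_g$ onto a single cusp. The vanishing of $\lambda_g\cdot(\alpha-\taut(\alpha))$ in the Chow ring for arbitrary $\alpha$ remains open.
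\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Tautological classes and tautological projection}
We work over $\CC$. Chow groups and cohomology have $\Q$-coefficients unless stated otherwise. For $g\geq1$ and $s\geq 0$, let $\X_g^s\to\A_g$ be the $s$-th fiber power of the universal principally polarized abelian variety, so that $\X_g^0=\A_g$. The tautological ring
$$\R^*(\X_g^s)\subset\CH^*(\X_g^s)$$
is generated by the Chern classes $\lambda_i$ of the Hodge bundle $\EE$, the normalized theta classes $\theta_i$, and the Poincar\'e classes $\eta_{ij}$.

We also need level covers. Let $\Lambda=\Z^{2g}$ with the standard symplectic form $(\,,)$, and let
$$V=\Lambda\otimes\Q\,,\qquad P=\Sp(V)\ltimes V^s\,,\qquad \Gamma(N)=\ker\big(P(\Z)\to P(\Z/N)\big)\,.$$
The group $P(\RR)$ acts transitively on $\DD=\HH_g\times(\CC^g)^s$, where $\HH_g$ is the Siegel space. We set
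$$\X_g^s(N)=[\Gamma(N)\backslash\DD]\,,\qquad \A_g(N)=\X_g^0(N)\,.$$
Then $\X_g^s(N)$ is a finite \'etale cover of $\X_g^s(1)=\X_g^s$, and is a quasi-projective variety for $N\geq3$. Its tautological ring is defined by pullback.

The class $\lambda_g$ vanishes on the boundary of a toroidal compactification \cite{CMOP}. Hence, if $\overline\alpha$ is an extension of $\alpha\in\CH^*(\X_g^s(N))$ to a nonsingular toroidal compactification, the product $\lambda_g\overline\alpha$ depends only on $\alpha$. The pairing
$$\langle\alpha,\beta\rangle=\int\lambda_g\,\overline\alpha\,\overline\beta$$
is perfect on the tautological ring, by \cite{vdG1} for $s=0$ and by \cite[Section 5.5]{TL} in general. Fix a homogeneous basis $\{\rho_i\}$ of the tautological ring, with dual basis $\{\rho_i^\vee\}$. The tautological projection of \cite{CMOP,TL} is
$$\taut^s(\alpha)=\sum_i\langle\alpha,\rho_i\rangle\,\rho_i^\vee\,.$$
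It commutes with pullback to higher level. We write $\taut$ for $\taut^0$.

\subsection{The homomorphism property}
Following Iribar L\'opez \cite{IL}, a pair of classes $(\alpha,\beta)$ has the {\em homomorphism property} if
$$\taut^s(\alpha\cdot\beta)=\taut^s(\alpha)\cdot\taut^s(\beta)\,.$$
Let $\Tor:\Mct_g\to\A_g$ be the Torelli map, and let $[\J_g]=\Tor_*[\Mct_g]$. On $\A_g$, the property has been established for
\begin{itemize}
\item[(i)] two classes supported on the non-simple locus \cite{IL},
\item[(ii)] the class $[\J_g]$ and a locus of abelian varieties containing an elliptic curve of given degree \cite{COP,IL,ILPT},
\item[(iii)] an arbitrary class and a class supported on abelian varieties with an elliptic isogeny factor, by work of Feusi, Iribar L\'opez, and Nesterov described in \cite[Section 1.4]{TL},
\item[(iv)] the pairs $([\J_g],[\A_2\times\A_{g-2}])$ for $g\leq8$ and $([\J_6],[\A_3\times\A_3])$.
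\end{itemize}
Case (iv) is due to Canning, Drakengren, Feusi, Holmes, Iribar L\'opez, Nesterov, Oprea, Pandharipande, Schmitt, and Sun \cite[Theorem 7]{TL}. They conjecture that every pair on $\A_g$ has the property \cite[Conjecture 8]{TL}, and they begin its study on $\X_g^s$.

\begin{definition}
The {\em defect} of a class $\alpha\in\CH^*(\X_g^s(N))$ is the Chow class
$$\D(\alpha)=\lambda_g\cdot\overline{\alpha-\taut^s(\alpha)}$$
on the compactification.
\end{definition}

The projection $\taut^s$ is multiplicative exactly when its kernel is an ideal, that is, when every defect is numerically trivial. The homomorphism property is thus a statement about intersection numbers. Our subject is the behavior of the defects under finer equivalence relations.

\subsection{Decomposition of the diagonal}
A cycle on a nonsingular projective variety is {\em Abel-Jacobi trivial} if its class in rational Deligne cohomology is zero. Equivalently, it is homologically trivial and maps to zero in the rational intermediate Jacobian. On a nonsingular proper Deligne-Mumford stack, we impose this condition after pullback to a nonsingular projective variety which surjects onto the stack.

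\begin{thm}[Decomposition of the diagonal]\label{t:diag}
Let $g\geq1$, $s\geq0$, and $N\geq3$. Let $\Ub$ be a nonsingular projective toroidal compactification of $\X_g^s(N)$, with diagonal $\Delta$. Then the cycle
\begin{equation}\label{e:diag}
\Delta_*(\lambda_g)-\sum_i\lambda_g\overline{\rho_i}\times\lambda_g\overline{\rho_i^\vee}\ \in\ \CH^*(\Ub\times\Ub)
\end{equation}
is Abel-Jacobi trivial.
\end{thm}

As a correspondence, \eqref{e:diag} sends $\overline\alpha$ to $\D(\alpha)$. Since the levels $N\leq2$ can be treated by pullback, we obtain:

\begin{cor}\label{c:hom}
For all $g$, $s$, and $N$, the defect of every class in $\CH^*(\X_g^s(N))$ is Abel-Jacobi trivial. In particular,
$$\taut^s:\CH^*(\X_g^s)\to\R^*(\X_g^s)$$
is a homomorphism of $\Q$-algebras.
\end{cor}

The case $s=0$ of the last assertion is \cite[Conjecture 8]{TL}.

\subsection{Hecke correspondences}
Theorem \ref{t:diag} rests on an identity which holds modulo rational equivalence. Define the quotient ring
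$$\CH^*_\lambda(\X_g^s(N))=\CH^*(\X_g^s(N))\,\big/\,\{\alpha\ |\ \lambda_g\overline\alpha=0\}\,.$$
As a vector space, it is the ideal generated by $\lambda_g$ in the Chow ring of the compactification. It is independent of the compactification (Section \ref{s:ann}), and both $\taut^s$ and $\D$ factor through it.

Let $\gamma\in P(\Q)$. If $M$ is a sufficiently divisible multiple of $N$, then $\gamma\Gamma(M)\gamma^{-1}\subset\Gamma(N)$, and the automorphisms $1$ and $\gamma$ of $\DD$ descend to finite \'etale morphisms
$$[1],\,[\gamma]:\X_g^s(M)\to\X_g^s(N)\,.$$
The normalized Hecke operator is $\T_\gamma=\frac1{\deg[1]}\,[1]_*[\gamma]^*$.

\begin{thm}[Hecke invariance]\label{t:hecke}
For all $g$, $s$, and $N$:
\begin{itemize}
\item[\textnormal{(i)}] The pullback $\CH^*_\lambda(\X_g^s)\to\CH^*_\lambda(\X_g^s(N))$ is an isomorphism.
\item[\textnormal{(ii)}] For every $\gamma\in P(\Q)$ and $\alpha\in\CH^*(\X_g^s(N))$, the equality
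$$\lambda_g\cdot\overline{\T_\gamma(\alpha)}=\lambda_g\cdot\overline\alpha$$
holds in the Chow ring of the compactification.
\end{itemize}
\end{thm}

We call irreducible subvarieties $Z,Z'\subset\A_g$ {\em Hecke related} if, for some $\gamma\in\Sp_{2g}(\Q)$ and some $M$, they are the images of one irreducible subvariety of $\A_g(M)$ under $[1]$ and $[\gamma]$.

\begin{cor}\label{c:related}\leavevmode
\begin{itemize}
\item[\textnormal{(i)}] If $Z$ and $Z'$ are Hecke related, then $\lambda_g[\overline{Z'}]=c\,\lambda_g[\overline Z]$ in $\CH^*(\Abar_g)$ for some $c\in\Q_{>0}$.
\item[\textnormal{(ii)}] If $g\leq3$, then $\D(\alpha)=0$ for every $N$ and every $\alpha\in\CH^*(\A_g(N))$.
\end{itemize}
\end{cor}

\subsection{Torelli pullbacks of Noether-Lefschetz cycles}
Let $J$ be a $\Q$-vector space of endomorphisms of $V$ which are self-adjoint for the symplectic form, with $\mathrm{id}\in J$. Let $\HH_J\subset\HH_g$ be the set of complex structures which commute with $J$. By a {\em Noether-Lefschetz locus} we mean an irreducible component of the image in $\A_g$ of some $\HH_J$. Examples are the product loci and the components of the locus where the N\'eron-Severi rank is at least a given number.

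\begin{thm}\label{t:torelli}
Let $g\geq2$, and let $\alpha$ lie in the subalgebra of $\CH^*(\A_g)$ generated by the $\lambda$ classes and the classes of all Noether-Lefschetz loci. Then
$$\lambda_g\cdot\overline{\Tor^*\alpha}=\lambda_g\cdot\overline{\Tor^*\taut(\alpha)}\ \in\ \CH^*(\Mbar_g)\,.$$
\end{thm}

The homomorphism property for $([\J_g],\alpha)$ says that the two sides have the same integrals against polynomials in the $\lambda$ classes. Theorem \ref{t:torelli} therefore extends \cite[Theorem 7]{TL} to every genus and every Noether-Lefschetz cycle, and replaces an equality of numbers by an equality of Chow classes.

\subsection{The support of \texorpdfstring{$\lambda_g$}{the top Hodge class}}
The geometric input is a general result about semiabelian schemes.

\begin{thm}[Support]\label{t:support}
Let $\G\to S$ be a semiabelian scheme of relative dimension $g$ over a nonsingular irreducible variety. Let $F$ be a finite group of rational sections of $\G$. For $y\in S$, let $F_y\subset F$ be the subgroup of sections which are regular at $y$. Then, for every character $\chi:F\to\CC^*$, the class $\lambda_g\in\CH^g(S)$ is supported on the closed set
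$$S_\chi=\{\,y\in S\ |\ \chi\text{ is trivial on }F_y\,\}\,.$$
\end{thm}

On a toroidal compactification of $\X_g^s(N)$, Theorem \ref{t:support} moves $\lambda_g$ to the part of the boundary where one prescribed vector $v\in\Lambda/N\Lambda$ is a vanishing cycle. The transvection along $v$ acts trivially on the Chow groups of that part of the boundary. Theorem \ref{t:hecke} follows because one transvection normally generates $P(\Q)$. Theorem \ref{t:diag} is then obtained by averaging over Hecke operators.

Several of the ideas have precedents. Torsion points were used to annihilate Euler classes by Sullivan \cite{Su}, and torsion line bundles were used to annihilate $\lambda_g$ on $\A_g$ by Ekedahl and van der Geer \cite{EvdG1}. The same authors represented $\lambda_g$ by a boundary cycle over the locus of torus rank at most 1 \cite{EvdG2}. That a character of a group of components confines an isotypic summand to a closed subset of the base is familiar from Ng\^o's work on endoscopy \cite{Ngo}. For modular curves, Theorem \ref{t:support} recovers the Manin-Drinfeld theorem. Higher dimensional analogues for cusps and for points over cusps are due to Ma, see \cite{Ma}, who also notes that the analogue for toroidal boundary divisors is false. Averaging Hecke translates to produce invariant forms is a standard device, see for example \cite{Ve}.

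\subsection{A conjecture}
The natural strongest statement is the following.

\begin{conj}\label{conj}
Every defect is zero. Equivalently, $\R^*(\X_g^s)\to\CH^*_\lambda(\X_g^s)$ is an isomorphism.
\end{conj}

We do not prove Conjecture \ref{conj}. It would follow from the vanishing of the single cycle \eqref{e:diag}. That cycle is defined over $\overline\Q$, and Beilinson has conjectured that Abel-Jacobi trivial cycles over $\overline\Q$ are zero \cite{Be}. By Theorem \ref{t:diag}, his conjecture implies Conjecture \ref{conj} for all complex cycles. None of the results above depends on a conjecture.

\section{The annihilator of \texorpdfstring{$\lambda_g$}{the top Hodge class}}\label{s:ann}

\subsection{Overview}
Hecke correspondences do not preserve a fixed toroidal compactification. We check here that the annihilator of $\lambda_g$ is intrinsic and functorial.

Let $U$ be a nonsingular irreducible Deligne-Mumford stack with a proper morphism to $\A_g$. A {\em semiabelian compactification} of $U$ is a nonsingular proper Deligne-Mumford stack $\Ub$, containing $U$ as a dense open substack, over which the abelian scheme of $U$ extends to a semiabelian scheme. The Hodge bundle on $\Ub$ is the dual of the relative Lie algebra. Because $U\to\A_g$ is proper, all fibers over $\Ub\smallsetminus U$ have positive torus rank. Nonsingular toroidal compactifications of $\X_g^s(N)$, always taken to lie over one of $\A_g(N)$, are examples. So is $\Mct_g\subset\Mbar_g$.

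\subsection{Boundary vanishing}
The following lemma is essentially \cite[Theorem 3 and Section 2.5]{CMOP}.

\begin{lem}\label{l:boundary}
Let $\G\to B$ be a semiabelian scheme of relative dimension $g$ over an irreducible variety. If the generic torus rank is at least $m$, then $\lambda_i\cap[B]=0$ for $i>g-m$.
\end{lem}

\begin{proof}
After replacing $B$ by a finite normal cover, the generic fiber contains $\mathbb G_m^m$. This subtorus extends to a closed subtorus of $\G$ by \cite[Proposition I.2.9]{FC}. Hence $\EE$ has a trivial quotient of rank $m$.
\end{proof}

Consequently $\lambda_g\overline\alpha\in\CH^*(\Ub)$ depends only on $\alpha\in\CH^*(U)$. There is a parallel statement in cohomology when $\Ub$ is a projective variety. Let $\Hp^*(U)$ be the image of $\Ho^*(\Ub)\to\Ho^*(U)$, which is independent of $\Ub$. If $\nu:\widetilde D\to\Ub$ is the disjoint union of resolutions of the boundary components, then
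\begin{equation}\label{e:deligne}
\ker\big(\Ho^*(\Ub)\to\Ho^*(U)\big)=\nu_*\Ho^*(\widetilde D)
\end{equation}
by \cite[Corollaire 8.2.8]{De}. Since $\nu^*\lambda_g=0$, the product $\lambda_g\overline a\in\Ho^*(\Ub)$ depends only on $a\in\Hp^*(U)$.

Let $\CH^*_\lambda(U)$ and $\Ho^*_\lambda(U)$ be the quotients of $\CH^*(U)$ and $\Hp^*(U)$ by the kernels of these multiplications by $\lambda_g$.

\subsection{Functoriality}

\begin{lem}\label{l:funct}
The ring $\CH^*_\lambda(U)$ does not depend on $\Ub$. Let $f:U'\to U$ be a proper morphism between stacks as above, such that the abelian scheme of $U'$ is isogenous to the pullback of that of $U$. Then $f^*$ and $f_*$ descend to $\CH^*_\lambda$, and $f^*$ is injective on $\CH^*_\lambda$ if $f$ is finite and surjective. For varieties, the same holds for $\Ho^*_\lambda$.
\end{lem}

\begin{proof}
Suppose first that $f$ extends to $\overline f:\Ub{}'\to\Ub$. The isogeny has an inverse up to multiplication by a nonzero integer. Both homomorphisms extend to the semiabelian schemes over $\Ub{}'$ by \cite[Proposition I.2.7]{FC}. We are in characteristic $0$, so $\overline f^*\EE\cong\EE$. Properness of $f$ gives $\overline f^{-1}(U)=U'$. Therefore
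\begin{equation}\label{e:funct}
\overline f^*(\lambda_g\overline\alpha)=\lambda_g\,\overline{f^*\alpha}\,,\qquad
\overline f_*(\lambda_g\overline{\alpha'})=\lambda_g\,\overline{f_*\alpha'}\,.
\end{equation}
If $f$ is finite and surjective, then $\overline f_*\overline f^*$ is multiplication by $\deg f$, so $\overline f^*$ is injective.

Any two semiabelian compactifications of $U$ are dominated by a third, so the case $f=\mathrm{id}$ proves the independence. For general $f$, an extension $\overline f$ exists after replacing $\Ub{}'$ by a resolution of the normalization of $\Ub{}'\times\Ub$ in $U'$.
\end{proof}

By \eqref{e:funct}, the Abel-Jacobi triviality of $\lambda_g\overline\alpha$ is also independent of $\Ub$ and preserved by $f^*$.

\section{The support of \texorpdfstring{$\lambda_g$}{the top Hodge class}}

\subsection{Overview}
We enlarge $\G$ to a scheme with disconnected fibers on which every element of $F$ is a regular section. The class $\lambda_g$ is then the restriction of a $\chi$-isotypic class, and such classes vanish away from $S_\chi$.

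\subsection{Torsion translations}

\begin{lem}\label{l:translation}
Let $B$ be a nonsingular affine variety, and let $\G\to B$ be an extension of an abelian scheme by a torus. Translation by a torsion section acts trivially on $\CH_*(\G)$.
\end{lem}

\begin{proof}
Pullback along a finite \'etale cover of $B$ is injective, so we may assume the torus is split. Let $\mathcal B$ be the abelian quotient. Then $\G$ is open in a vector bundle over $\mathcal B$, so the flat pullback $\CH_*(\mathcal B)\to\CH_*(\G)$ is surjective. It commutes with translations, and we are reduced to $\G=\mathcal B$.

Let $n$ be the order of the section, let $t$ be the translation, and let $m_n$ be multiplication by $n$. The operator $m_n^*$ on $\CH^*(\mathcal B)$ is diagonalizable, with powers of $n$ as eigenvalues \cite{DM}, so it is surjective. The identity $t^*m_n^*=m_n^*$ then gives $t^*=\mathrm{id}$.
\end{proof}

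\subsection{Proof of Theorem \ref{t:support}}
For $h\in F$, let $S^h\subset S$ be the open set where $h$ is regular. The complement of $S_\chi$ is the union of the $S^h$ with $\chi(h)\neq1$, so $S_\chi$ is closed. After removing it, we may assume $S_\chi=\emptyset$, and we must show $\lambda_g=0$. We may use $\CC$-coefficients.

\vspace{6pt}
\noindent{\em Step 1: the graphs $h(S^h)\subset\G$ are closed and pairwise disjoint.}
Let $n=|F|$. The kernel $\G[n]$ is closed in $\G$, and is \'etale and separated over $S$. In particular it is nonsingular, so its irreducible components are disjoint. The closure of the graph of $h$ is one of these components. It is \'etale, separated, and birational over $S$, hence maps isomorphically onto an open subset. It is therefore equal to $h(S^h)$.

\vspace{6pt}
\noindent{\em Step 2: adding components.}
Take one copy $\{h\}\times\G$ of $\G$ for each $h\in F$. Glue the copies by
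$$(h,x)\sim\big(h',\,x+(h-h')\big)\qquad\text{over }S^{h-h'}.$$
The cocycle condition holds because each $F_y$ is a subgroup. We obtain a smooth $S$-scheme $\N$ of finite type. The graph of each gluing map is the preimage of a graph from Step 1 under the difference map $\G\times_S\G\to\G$. It is closed, so $\N$ is separated.

The group $F$ acts on $\N$ over $S$ by $k\cdot(h,x)=(h+k,x)$. It permutes the sections
$$z_h=(h,0):S\to\N\,,$$
which are pairwise disjoint by Step 1. The class
$$\zeta=\sum_{h\in F}\chi(h)^{-1}\,[z_h(S)]$$
lies in the $\chi$-isotypic summand $\CH_*(\N)^\chi$. The normal bundle of $z_0$ is $\EE^\vee$, so
$$z_0^*(\zeta)=(-1)^g\lambda_g\,.$$

\vspace{6pt}
\noindent{\em Step 3: the group $\CH_*(\N)^\chi$ is zero.}
We show $\CH_*(\N|_C)^\chi=0$ for every closed subset $C\subset S$ by noetherian induction. If $C\neq\emptyset$, choose a nonempty open subset $B\subset C$ which is affine, irreducible, and nonsingular, and on which the torus rank and the subgroup $F_y$ are constant. Then $\G|_B$ is an extension of an abelian scheme by a torus, and $\N|_B$ is a disjoint union of copies of $\G|_B$ indexed by $F/F_y$.

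Since $S_\chi=\emptyset$, there is an element $k\in F_y$ with $\chi(k)\neq1$. It preserves each copy of $\G|_B$ and acts there as a torsion translation. By Lemma \ref{l:translation}, it acts trivially on $\CH_*(\N|_B)$. Hence $\CH_*(\N|_B)^\chi=0$. The localization sequence
$$\CH_*(\N|_{C\smallsetminus B})\to\CH_*(\N|_C)\to\CH_*(\N|_B)\to0$$
is $F$-equivariant and remains exact on $\chi$-isotypic summands, which completes the induction.

We conclude that $\zeta=0$, and so $\lambda_g=0$. \qed

\section{Hecke invariance}

\subsection{Overview}
Fix $g$ and $s$, and write $U_N=\X_g^s(N)$. We recall the structure of the toroidal boundary, and then apply Theorem \ref{t:support} to the group of $N$-torsion sections.

\subsection{Toroidal strata}\label{s:strata}
The facts collected here are standard, see \cite[Chapters IV and VI]{FC}, \cite{Pi}, and \cite[Section 1]{Wi}. Choose a smooth projective admissible cone decomposition for $\X_g^s$, compatible with one for $\A_g$. For $N\geq3$, it defines a nonsingular projective semiabelian compactification $\Ub_N$ with an action of $P(\Z)/\Gamma(N)$.

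The variety $\Ub_N$ has finitely many locally closed strata. Each is attached to an isotropic subspace $W\subset V$, taken up to $\Gamma(N)$, and to a cone. Let $r=\dim W$. After a change of symplectic basis of $\Lambda$, we may write the abelian variety of $\tau\in\HH_g$ as $\CC^g/(\Z^g+\tau\Z^g)$, with $W\cap\Lambda$ spanned by the last $r$ basis vectors of $\Z^g$. For $(\tau,z_1,\dots,z_s)\in\DD$, let $\tau'$ be the lower right $r\times r$ block of $\tau$, and let $z_i'$ consist of the last $r$ entries of $z_i$.

The charts at $W$ are built by applying $\exp(2\pi \sqrt{-1}\,\cdot/N)$ to the entries of $\tau',z_1',\dots,z_s'$, and passing to torus embeddings in the resulting coordinates. The cones attached to $W$ have generators of the form
\begin{equation}\label{e:cone}
(b_j,\,b_ju_{j1},\dots,b_ju_{js})\,,\qquad u_{ji}\in\RR^r\,,
\end{equation}
where the $b_j$ are positive semidefinite $r\times r$ matrices with positive definite sum. The stratum of such a cone is an algebraic torsor under a quotient of the torus. We use two consequences for a stratum $Z$ attached to $W$.

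\begin{itemize}
\item[(a)] Identify $F=\frac1N\Lambda/\Lambda$ with the group of $N$-torsion sections over $U_N$. For $y\in Z$, the subgroup $F_y$ is the image of $\frac1N(W^\perp\cap\Lambda)$.

Indeed, the periods in $W^\perp\cap\Lambda$ are those which do not involve $\tau'$, and the semiabelian fiber at $y$ is the quotient of $\CC^g$ by them. The corresponding sections extend and exhaust the $N$-torsion of that fiber. No other section extends, by Step 1 in the proof of Theorem \ref{t:support}.

\item[(b)] For $w\in\Lambda$, let $t_w\in P(\Z)$ be the transvection $x\mapsto x+(x,w)w$. If $w\in W\cap\Lambda$, then $t_w$ preserves $Z$ and acts on it through an element of the torus.

Indeed, $t_w$ adds $\pm ww^{t}$ to $\tau'$ and fixes the other coordinates.
\end{itemize}

\subsection{The action of \texorpdfstring{$P(\Q)$}{P(Q)}}
For Theorem \ref{t:diag} we must allow parameters. Let $Q$ be a nonsingular irreducible projective variety. By Lemma \ref{l:funct}, the pullbacks $[\gamma]^*$ define actions of $P(\Q)$ on
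\begin{equation}\label{e:limits}
\varinjlim_N\CH^*_\lambda(U_N\times Q)\qquad\text{and}\qquad\varinjlim_N\Ho^*_\lambda(U_N\times Q)\,,
\end{equation}
and the transition maps in both limits are injective.

\begin{prop}\label{p:trivial}
The group $P(\Q)$ acts trivially on both rings \eqref{e:limits}.
\end{prop}

\begin{proof}
Fix a primitive vector $v\in\Lambda$, and let $N\geq3$. We apply Theorem \ref{t:support} to $S=\Ub_N$ and to the character
$$\chi(x)=\exp\big(2\pi \sqrt{-1}\,(x,v)\big)$$
of $F=\frac1N\Lambda/\Lambda$. Since $\Lambda$ is unimodular, $\chi$ is trivial on $\frac1N(W^\perp\cap\Lambda)$ if and only if
\begin{equation}\label{e:vW}
v\in(W\cap\Lambda)+N\Lambda\,.
\end{equation}
By (a), the closed set $S_\chi$ is the union of the strata which satisfy \eqref{e:vW}.

Let $Z$ be such a stratum, and choose $w\in W\cap\Lambda$ congruent to $v$ modulo $N$. Then $t_v$ and $t_w$ agree modulo $\Gamma(N)$. By (b), $t_v$ acts on $Z\times Q$ through a torus. A torus is connected by chains of rational curves, so $t_v$ acts trivially on the Chow groups and on the Borel-Moore homology of $Z\times Q$.

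Now $t_v$ generates a {\em finite} group of automorphisms of $\Ub_N$. Taking nontrivial isotypic summands in the localization sequences, and inducting on the number of strata, we find that $t_v$ acts trivially on
$$\CH_*(S_\chi\times Q)\qquad\text{and}\qquad\Ho_*(S_\chi\times Q)\,.$$
By Theorem \ref{t:support}, $\lambda_g$ is supported on $S_\chi$. Hence every multiple of $\lambda_g$, in the Chow ring or in the cohomology of $\Ub_N\times Q$, is pushed forward from $S_\chi\times Q$ and is fixed by $t_v$. By \eqref{e:funct}, $t_v$ acts trivially on $\CH_\lambda^*(U_N\times Q)$ and $\Ho^*_\lambda(U_N\times Q)$.

Since $N$ was arbitrary, the kernel of the action of $P(\Q)$ on either limit contains $t_v$. The only noncentral normal subgroup of $\Sp_{2g}(\Q)$ is the whole group, so the kernel contains $\Sp_{2g}(\Q)$. It then contains the commutators of $-\mathrm{id}$ with all translations, and these fill $V^s$.
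\end{proof}

\subsection{Proofs of Theorem \ref{t:hecke} and Corollary \ref{c:related}}
Take $Q$ to be a point. By Proposition \ref{p:trivial}, a class in $\CH_\lambda^*(U_N)$ equals its average under $P(\Z)/\Gamma(N)$, and the average is pulled back from $U_1$. Together with the injectivity in Lemma \ref{l:funct}, this proves Theorem \ref{t:hecke}(i). The Proposition also gives
\begin{equation}\label{e:equal}
[\gamma]^*=[1]^*:\CH^*_\lambda(U_N)\to\CH^*_\lambda(U_M)\,.
\end{equation}
Applying $\frac1{\deg[1]}[1]_*$ proves Theorem \ref{t:hecke}(ii). By the same argument, $\T_\gamma$ is the identity on $\CH^*_\lambda(U_N\times Q)$ for every $Q$, and on $\Ho^*_\lambda(U_N)$.

The map \eqref{e:equal} is an isomorphism by part (i). Both $\frac1{\deg[1]}[1]_*$ and $\frac1{\deg[\gamma]}[\gamma]_*$ are left inverses, so they coincide. Corollary \ref{c:related}(i) follows. For $g\leq3$, we have $\CH^*(\A_g)=\R^*(\A_g)$, see \cite{vdG2}. Corollary \ref{c:related}(ii) then follows from Theorem \ref{t:hecke}(i). \qed

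\section{Decomposition of the diagonal}

\subsection{Overview}
Fix $N\geq3$. Let $U=U_N$ and $n=\dim U$. We construct a combination of Hecke operators which makes every pure cohomology class tautological. By Proposition \ref{p:trivial}, this operator does not change $\lambda_g\overline\alpha$ even modulo rational equivalence, which gives control of Abel-Jacobi invariants.

\subsection{Integrability}
Write $Y=\operatorname{Im}\tau$ and $y_i=\operatorname{Im}z_i$ on $\DD$, and let
$$\varphi=-\log\det Y+\sum_{i=1}^s y_i^{t}\,Y^{-1}y_i\,.$$
Then $\Omega=dd^c\varphi$ is the Siegel-Jacobi K\"ahler form. It is invariant under $P(\RR)$ and descends to $U$.

\begin{lem}\label{l:L1}
Every smooth differential form $\omega$ on $\Ub_N$ satisfies $\int_U|\omega|_\Omega\,\Omega^n<\infty$.
\end{lem}

\begin{proof}
We first extend $\Omega$ as a current. The function $\varphi$ depends only on imaginary parts, so it is well defined on the interior of each chart of Section \ref{s:strata}. Near a point of the stratum of the cone \eqref{e:cone}, we have
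$$(Y,y_1,\dots,y_s)=(Y^0,y_1^0,\dots,y_s^0)+\sum_jt_j\,(b_j,b_ju_{j1},\dots,b_ju_{js})\,.$$
Here the $b_j$ and $u_{ji}$ are extended by zeros, the first summand stays in a compact subset of $\{Y^0>0\}$, and $t_j=-\frac N{2\pi}\log|q_j|\geq0$ for suitably scaled local equations $q_j$ of the boundary. We have $\det Y\geq\det Y^0$. The formula $y^tY^{-1}y=\sup_x\,(2x^ty-x^tYx)$ gives
$$y_i^tY^{-1}y_i\ \leq\ (y_i^0)^t(Y^0)^{-1}y_i^0+\sum_jt_j\,u_{ji}^tb_ju_{ji}\,.$$
So for large $C$, the plurisubharmonic function $\varphi+C\sum_j\log|q_j|$ is bounded above, and extends across the boundary. Hence $\Omega$ has locally finite mass on $\Ub_N$. By the Skoda-El Mir theorem, its extension by zero is a closed positive current.

Let $\omega_0$ be a K\"ahler form on $\Ub_N$. On a compact K\"ahler manifold, the non-pluripolar product of closed positive $(1,1)$-currents has finite mass \cite[Proposition 1.6]{BEGZ}. Where the currents are smooth, it is the usual product. Therefore
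\begin{equation}\label{e:mass}
\int_U(\Omega+\omega_0)^n<\infty\,.
\end{equation}

At a point of $U$, let $\mu_1,\dots,\mu_n$ be the eigenvalues of $\omega_0$ with respect to $\Omega$. An $\omega_0$-unitary coframe which diagonalizes both forms has $\Omega$-lengths $\sqrt{\mu_j}$. The coefficients of $\omega$ in this coframe are uniformly bounded, and each index $j$ occurs at most twice in a monomial. For a constant $C'$, we obtain
$$|\omega|_\Omega\,\Omega^n\ \leq\ C'\prod_{j=1}^n(1+\mu_j)\,\Omega^n=C'\,(\Omega+\omega_0)^n\,,$$
and we conclude by \eqref{e:mass}.
\end{proof}

\subsection{Averaging}
Let $\R\Ho^*(U)\subset\Hp^*(U)$ be the image of the tautological ring.

\begin{lem}\label{l:invariant}
The class on $U$ of a closed $P(\RR)$-invariant real form on $\DD$ lies in $\R\Ho^*(U)\otimes\RR$.
\end{lem}

\begin{proof}
Let $\mathfrak g=\mathfrak{sp}_{2g}(\RR)$ and $\mathfrak k=\mathfrak u(g)$. Since $V^s$ is abelian, the complex of invariant forms is the relative Lie algebra complex of $(\mathfrak g,\mathfrak k)$ with coefficients in $E=\wedge^*(V_\RR^s)^\vee$. A nontrivial irreducible finite dimensional representation has no $(\mathfrak g,\mathfrak k)$-cohomology, by Wigner's lemma \cite[Chapters I and II]{BW}. The cohomology of the complex is therefore
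$$\Ho^*(\mathfrak g,\mathfrak k;\RR)\otimes E^{\mathfrak g}\,.$$
The first factor is the cohomology of the Lagrangian Grassmannian, and is generated by the Chern forms of $\EE$. By the first fundamental theorem for the symplectic group, the second factor is generated by the 2-forms obtained by pairing two copies of $V$. Up to scalars, these represent $\theta_i$ and $\eta_{ij}$: they do so on each fiber \cite[Section 5.2]{TL}, and a degree 2 class on which fiberwise multiplication by $m$ acts by $m^2$ is determined by its restriction to a fiber.
\end{proof}

\begin{prop}\label{p:average}
There is a finite sum $\Pi=\sum c_\gamma\T_\gamma$, with $c_\gamma\in\Q$ and $\sum c_\gamma=1$, such that
$$\Pi\big(\Hp^*(U)\big)\subset\R\Ho^*(U)\,.$$
\end{prop}

\begin{proof}
Let $a=(a_1,\dots,a_m)$ be a basis of $\Hp^*(U)$, represented by a tuple $\omega$ of closed smooth real forms on $\Ub_N$. We have $\DD=P(\RR)/\mathrm U(g)$. By means of a left invariant frame on $P(\RR)$, we view $\omega$ as a $\mathrm U(g)$-equivariant function on $\Gamma(N)\backslash P(\RR)$ with values in a Euclidean space. Pullback by $\gamma\in P(\Q)$ becomes left translation. The function is integrable by Lemma \ref{l:L1}. Its mean value is $\mathrm U(g)$-invariant, and so defines a tuple $\omega_\infty$ of $P(\RR)$-invariant forms.

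Give each $\Gamma(M)\backslash P(\RR)$ its invariant probability measure. For $p=1,2$, let $L^p$ be the completion of the union over $M$ of the spaces of vector valued $L^p$ functions on $\Gamma(M)\backslash P(\RR)$. The group $P(\Q)$ acts on $L^p$ by isometries which preserve mean values.

A $P(\Q)$-invariant vector $f\in L^2$ is constant. Indeed, if $f$ is approximated by a function of level $M$ divisible by $N$, then it is approximated at least as well by the average of that function over $\Gamma(N)/\Gamma(M)$. So $f$ has level $N$. It is then a locally integrable function on $P(\RR)$ which is invariant under the dense subgroup $P(\Q)$.

For arbitrary $f\in L^2$, the closed convex hull of the orbit of $f$ has a unique vector of least norm. This vector is invariant, hence constant, hence equal to the mean value of $f$. Since $L^2$ is dense in $L^1$ and convex combinations of translations do not increase the $L^1$ norm, the mean value of any $f\in L^1$ lies in the $L^1$-closed convex hull of its orbit.

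We apply this to $\omega$ and then average over $\Gamma(N)$. We obtain convex combinations $\Pi_j$ of Hecke operators with
$$\Pi_j(\omega)\to\omega_\infty\quad\text{in }L^1\text{ on }U\,.$$
The convergence holds also as currents, so $\omega_\infty$ is closed. Pairing with closed forms of compact support and using Poincar\'e duality, we see that $\Pi_j(a)\to[\omega_\infty]$ in $\Ho^*(U,\RR)^m$.

The real affine span of the rational vectors $\T_\gamma(a)$ is closed, so it contains $[\omega_\infty]$. By Lemma \ref{l:invariant}, it meets $\R\Ho^*(U)^m\otimes\RR$. Two rational affine subspaces which meet over $\RR$ also meet over $\Q$, and we obtain $\Pi$.
\end{proof}

The operator $\Pi$ is the identity on $\Ho^*_\lambda(U)$. Hence, for the compactification $\Ub$ of Theorem \ref{t:diag},
\begin{equation}\label{e:span}
\lambda_g\cdot\Ho^*(\Ub)\ \text{ is spanned by the classes }\ \lambda_g\overline{\rho_i}\,.
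\end{equation}

\subsection{Proof of Theorem \ref{t:diag}}
For a nonsingular projective variety $X$, Deligne cohomology fits into the exact sequence
\begin{equation}\label{e:DB}
0\to \mathsf J^k(X)\to\Ho^{2k}_{\mathcal D}(X,\Q(k))\to\mathsf{Hdg}^k(X)\to0\,,
\end{equation}
where the rational intermediate Jacobian $\mathsf J^k(X)$ is a quotient of $\Ho^{2k-1}(X,\CC)$. The sequence and the cycle map $\cl_{\mathcal D}$ are compatible with pullback, pushforward, and products. An algebraic cycle acts on $\mathsf J^*(X)$ through cup product with its cohomology class, see \cite[Section 7]{EV}.

\begin{prop}\label{p:AJ}
Let $Q$ be a nonsingular irreducible projective variety. Suppose $\alpha\in\CH^k(U\times Q)$ satisfies
\begin{equation}\label{e:orth}
\pr_{Q*}\big(\overline\rho\cdot\lambda_g\overline\alpha\big)=0\in\CH^*(Q)\qquad\text{for all }\rho\in\R^*(U)\,.
\end{equation}
Then $\lambda_g\overline\alpha\in\CH^{k+g}(\Ub\times Q)$ is Abel-Jacobi trivial.
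\end{prop}

\begin{proof}
The operator $\Pi$ is the identity on $\CH^*_\lambda(U\times Q)$. We may therefore replace $\alpha$ by $\Pi(\alpha)$ without changing the Chow class $\lambda_g\overline\alpha$. By Proposition \ref{p:average} and the K\"unneth formula, we then have
$$\cl(\alpha)=\sum_i\rho_i\otimes e_i\in\Ho^*(U)\otimes\Ho^*(Q)\,,\qquad\text{so}\qquad\cl(\lambda_g\overline\alpha)=\sum_i\lambda_g\overline{\rho_i}\otimes e_i\,.$$
Condition \eqref{e:orth} for $\rho=\rho_j^\vee$ gives $e_j=0$. Thus $\alpha$ is homologically trivial on $U\times Q$.

Let $\nu:\widetilde D\times Q\to\Ub\times Q$ be the map from the resolved boundary divisors. By \eqref{e:deligne}, the Hodge class $\cl(\overline\alpha)$ lies in the image of $\nu_*$. Polarizable Hodge structures are semisimple, so it is the image of a Hodge class. By \eqref{e:DB}, that Hodge class lifts to
$$\xi\in\Ho^{2k-2}_{\mathcal D}(\widetilde D\times Q,\Q(k-1))\,.$$
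The difference $\cl_{\mathcal D}(\overline\alpha)-\nu_*\xi$ lies in $\mathsf J^k(\Ub\times Q)$. Let $b\in\Ho^{2k-1}(\Ub\times Q,\CC)$ represent it.

By Lemma \ref{l:boundary}, $\nu^*\lambda_g=0$ in the Chow ring, so $\lambda_g\cdot\nu_*\xi=0$. Hence $\cl_{\mathcal D}(\lambda_g\overline\alpha)$ is represented by $\lambda_g\cdot b$. By \eqref{e:span}, we can write
$$\lambda_g\cdot b=\sum_i\lambda_g\overline{\rho_i}\otimes b_i\,,\qquad b_i\in\Ho^{2(k-\deg\rho_i)-1}(Q,\CC)\,.$$
If $[b_i]\in\mathsf J^{k-\deg\rho_i}(Q)$ denotes the image of $b_i$, then
$$\cl_{\mathcal D}(\lambda_g\overline\alpha)=\sum_i\cl_{\mathcal D}(\lambda_g\overline{\rho_i})\times[b_i]\,.$$
Multiply by $\overline{\rho_j^\vee}$ and push forward to $Q$. The right side gives $[b_j]$, and the left side gives $0$ by \eqref{e:orth}. So all $[b_j]$ vanish.
\end{proof}

To prove Theorem \ref{t:diag}, take $Q=\Ub$ and
$$\overline\alpha=\Delta_*(1)-\sum_i\overline{\rho_i}\times\lambda_g\overline{\rho_i^\vee}\ \in\ \CH^n(\Ub\times\Ub)\,.$$
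Then $\lambda_g\overline\alpha$, with $\lambda_g$ pulled back from the first factor, is the cycle \eqref{e:diag}. For $\rho\in\R^*(U)$,
$$\pr_{Q*}\big(\overline\rho\cdot\lambda_g\overline\alpha\big)=\lambda_g\overline\rho-\sum_i\langle\rho,\rho_i\rangle\,\lambda_g\overline{\rho_i^\vee}=0\,.$$
Proposition \ref{p:AJ} applies. \qed

\section{Noether-Lefschetz cycles and the Torelli map}

\subsection{Overview}
For $\alpha\in\CH^*(\A_g)$, let
$$\delta(\alpha)=\lambda_g\cdot\overline{\Tor^*(\alpha-\taut(\alpha))}\in\CH^*(\Mbar_g)\,.$$
By Lemma \ref{l:funct}, $\delta$ factors through $\CH^*_\lambda(\A_g)$. By Corollary \ref{c:hom} and \eqref{e:funct}, $\delta(\alpha)$ is always homologically trivial. We use Hecke invariance to reduce Theorem \ref{t:torelli} to three product cycles.

\subsection{Loci of small codimension}

\begin{lem}\label{l:classify}
Let $g\geq7$, and let $Z\subsetneq\A_g$ be a Noether-Lefschetz locus of codimension at most $2g-3$. In $\CH^*_\lambda(\A_g)$, the class $[Z]$ is a multiple of one of
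\begin{equation}\label{e:three}
[\A_1\times\A_{g-1}]\,,\qquad[\A_2\times\A_{g-2}]\,,\qquad[\A_1\times\A_1\times\A_{g-2}]\,.
\end{equation}
\end{lem}

\begin{proof}
Let $Z$ come from $\HH_J$, and let $u\in J_\RR$ be nonscalar. At a point of $\HH_J$, the endomorphism $u$ is complex linear and self-adjoint for a positive definite Hermitian form. So $V_\RR$ is the orthogonal sum of the eigenspaces of $u$, which are symplectic of dimensions $2g_1,\dots,2g_k$. The complex structures commuting with $u$ form a submanifold
$$\HH_u\cong\HH_{g_1}\times\cdots\times\HH_{g_k}$$
of codimension $\sum_{i<j}g_ig_j$, which contains $\HH_J$. If all $g_i\leq g-3$, the parts can be divided into two groups, each of sum at least $3$. The codimension is then at least $3(g-3)>2g-3$. Hence the partition of $u$ is
$$(1,g-1)\,,\qquad(2,g-2)\,,\qquad\text{or}\qquad(1,1,g-2)\,.$$

We claim that $\HH_J=\HH_u$ for some $u\in J$. If an element of $J_\RR$ has three eigenvalues, then so does a nearby element $u\in J$. In that case $\HH_u$ is connected of codimension $2g-3$, so $\HH_J=\HH_u$. Otherwise, every element of $J_\RR\smallsetminus\RR\,\mathrm{id}$ has exactly two eigenvalues. The multiplicity of the larger one is locally constant, and it changes under $u\mapsto-u$. So $J_\RR\smallsetminus\RR\,\mathrm{id}$ is disconnected, and $\dim J=2$. The claim follows.

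Conjugate eigenvalues of the rational matrix $u$ have equal multiplicities, so the eigenvalue of largest multiplicity is rational. By Witt's theorem, an element of $\Sp_{2g}(\Q)$ moves its eigenspace to a coordinate symplectic subspace. Therefore $Z$ is Hecke related to the image of $\A_1\times\A_{g-1}$, of $\A_2\times\A_{g-2}$, or of $H\times\A_{g-2}$ for a Humbert surface $H\subset\A_2$. Since $\CH^1(\A_2)$ is spanned by $[\A_1\times\A_1]$, Corollary \ref{c:related}(i) completes the proof.
\end{proof}

\subsection{The three product cycles}

\begin{lem}\label{l:three}
The map $\delta$ vanishes on the classes \eqref{e:three}.
\end{lem}

\begin{proof}
Let $\alpha$ be the second or the third class, of codimension $2g-4$ or $2g-3$. Torelli pullbacks of product cycles are tautological \cite[Theorem 5]{TL}, so
$$\Tor^*(\alpha-\taut(\alpha))\in\R^*(\Mct_g)\,.$$
Since $\delta(\alpha)$ is homologically trivial, this class lies in the kernel of the $\lambda_g$-pairing
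$$\R^d(\Mct_g)\times\R^{2g-3-d}(\Mct_g)\to\Q\,.$$
The pairing is perfect for $d=2g-3$ by \cite{FP,GV}, and for $d=2g-4$ by \cite[Theorem 4]{CLS}. So the class is already zero on $\Mct_g$. This use of the pairing follows \cite[Section 3.6]{TL}, and for $[\A_2\times\A_{g-2}]$ it gives the equality predicted there.

For the first class we work on $\Abar_g$. Let $\A_g^{\leq1}\subset\Abar_g$ be the locus of torus rank at most $1$, and let $\mathcal S\subset\A_g^{\leq1}$ be the locus of products of $\mathbb G_m$ with an abelian variety. The main theorem of \cite{EvdG2} states that $\lambda_g$ is a nonzero multiple of $[\mathcal S]$ in $\CH^g(\A_g^{\leq1})$. By Lemma \ref{l:boundary}, $\lambda_{g-1}$ annihilates cycles supported outside $\A_g^{\leq1}$. Hence
\begin{equation}\label{e:EvdG}
\lambda_{g-1}[\overline{\mathcal S}]\in\Q\cdot\lambda_g\lambda_{g-1}\subset\CH^*(\Abar_g)\,.
\end{equation}

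The product map extends to $\Abar_1\times\A_{g-1}\to\A_g^{\leq1}$, and sends $\{\infty\}\times\A_{g-1}$ onto $\mathcal S$. Choose a nonsingular modification $B$ of $\Abar_1\times\Abar_{g-1}$, which is an isomorphism over $\Abar_1\times\A_{g-1}$, with a morphism $f:B\to\Abar_g$ extending the product map. The bundle $f^*\EE$ is the sum of the Hodge bundles of the two factors. If $\lambda'$ and $\lambda''$ are their top Chern classes, then $f^*\lambda_g=\lambda'\lambda''$.

The class $\lambda'$ is a multiple of the fiber of $B\to\Abar_1$ over $\infty$. That fiber consists of the closure $B_\infty$ of $\{\infty\}\times\A_{g-1}$ and of divisors over the boundary of $\Abar_{g-1}$. The latter are annihilated by $\lambda''$. On $B_\infty$ we have $\lambda'=0$, and so $\lambda''=f^*\lambda_{g-1}$. It follows that $\lambda_g\cdot f_*[B]$ is a multiple of $\lambda_{g-1}[\overline{\mathcal S}]$.

By \eqref{e:EvdG}, the class $[\A_1\times\A_{g-1}]$ is a multiple of $\lambda_{g-1}$ in $\CH^*_\lambda(\A_g)$. The map $\delta$ vanishes on tautological classes, so the proof is complete.
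\end{proof}

\subsection{Proof of Theorem \ref{t:torelli}}
The kernel of $\delta$ is the equalizer of
$$\Tor^*,\ \Tor^*\circ\taut:\ \CH^*(\A_g)\to\CH^*_\lambda(\Mct_g)\,.$$
Both maps are ring homomorphisms by Corollary \ref{c:hom}. The kernel is therefore a subalgebra, and it contains $\R^*(\A_g)$. It remains to show $\delta([Z])=0$ for a Noether-Lefschetz locus $Z\subsetneq\A_g$.

\begin{itemize}
\item If $g\leq6$, the cycle class map $\CH^*(\Mbar_g)\to\Ho^*(\Mbar_g)$ is injective \cite{CL}, and $\delta([Z])$ is homologically trivial.
\item If $Z$ has codimension greater than $2g-3$, then $\delta([Z])$ has codimension greater than $\dim\Mbar_g$.
\item In the remaining cases, Lemmas \ref{l:classify} and \ref{l:three} apply. \qed
\end{itemize}

\begin{thebibliography}{99}

\bibitem{Be} A. Beilinson, \emph{Height pairing between algebraic cycles}, in: $K$-theory, arithmetic and geometry, Lecture Notes in Math. 1289, Springer, 1987.

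\bibitem{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj, and A. Zeriahi, \emph{Monge-Amp\`ere equations in big cohomology classes}, Acta Math. \textbf{205} (2010).

\bibitem{TL} S. Canning, L. Drakengren, J. Feusi, D. Holmes, A. Iribar L\'opez, D. Nesterov, D. Oprea, R. Pandharipande, J. Schmitt, and Z. Sun, \emph{Torelli loci, product cycles, and the homomorphism conjecture for $\A_g$}, arXiv:2601.04353.

\bibitem{CL} S. Canning and H. Larson, \emph{On the Chow and cohomology rings of moduli spaces of stable curves}, arXiv:2208.02357.

\bibitem{CLS} S. Canning, H. Larson, and J. Schmitt, \emph{The Gorenstein property and Pixton's conjecture for compact type moduli}, arXiv:2607.02249.

\bibitem{CMOP} S. Canning, S. Molcho, D. Oprea, and R. Pandharipande, \emph{Tautological projection for cycles on the moduli space of abelian varieties}, arXiv:2401.15768.

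\bibitem{COP} S. Canning, D. Oprea, and R. Pandharipande, \emph{Tautological and non-tautological cycles on the moduli space of abelian varieties}, arXiv:2408.08718.

\bibitem{De} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES \textbf{44} (1974).

\bibitem{DM} C. Deninger and J. Murre, \emph{Motivic decomposition of abelian schemes and the Fourier transform}, J. Reine Angew. Math. \textbf{422} (1991).

\bibitem{EvdG1} T. Ekedahl and G. van der Geer, \emph{The order of the top Chern class of the Hodge bundle on the moduli space of abelian varieties}, Acta Math. \textbf{192} (2004).

\bibitem{EvdG2} T. Ekedahl and G. van der Geer, \emph{Cycles representing the top Chern class of the Hodge bundle on the moduli space of abelian varieties}, Duke Math. J. \textbf{129} (2005).

\bibitem{EV} H. Esnault and E. Viehweg, \emph{Deligne-Beilinson cohomology}, in: Beilinson's conjectures on special values of $L$-functions, Academic Press, 1988.

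\bibitem{FP} C. Faber and R. Pandharipande, \emph{Relative maps and tautological classes}, J. Eur. Math. Soc. \textbf{7} (2005).

\bibitem{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem{vdG1} G. van der Geer, \emph{Cycles on the moduli space of abelian varieties}, in: Moduli of curves and abelian varieties, Vieweg, 1999.

\bibitem{vdG2} G. van der Geer, \emph{The Chow ring of the moduli space of abelian threefolds}, J. Algebraic Geom. \textbf{7} (1998).

\bibitem{GV} T. Graber and R. Vakil, \emph{Relative virtual localization and vanishing of tautological classes on moduli spaces of curves}, Duke Math. J. \textbf{130} (2005).

\bibitem{IL} A. Iribar L\'opez, \emph{Noether-Lefschetz cycles on the moduli space of abelian varieties}, preprint, 2024.

\bibitem{ILPT} A. Iribar L\'opez, R. Pandharipande, and H.-H. Tseng, \emph{Gromov-Witten theory of $\mathsf{Hilb}^n(\CC^2)$ and Noether-Lefschetz theory of $\A_g$}, preprint, 2025.

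\bibitem{Ma} S. Ma, \emph{Zero-cycles over zero-dimensional cusps}, arXiv:2103.02871.

\bibitem{Ngo} B. C. Ng\^o, \emph{Fibration de Hitchin et endoscopie}, Invent. Math. \textbf{164} (2006).

\bibitem{Pi} R. Pink, \emph{Arithmetical compactification of mixed Shimura varieties}, Bonner Math. Schriften 209, 1990.

\bibitem{Su} D. Sullivan, \emph{La classe d'Euler r\'eelle d'un fibr\'e vectoriel \`a groupe structural $\mathrm{SL}_n(\Z)$ est nulle}, C. R. Acad. Sci. Paris \textbf{281} (1975).

\bibitem{Ve} T. N. Venkataramana, \emph{Cohomology of compact locally symmetric spaces}, Compositio Math. \textbf{125} (2001).

\bibitem{Wi} J. Wildeshaus, \emph{Mixed sheaves on Shimura varieties and their higher direct images in toroidal compactifications}, arXiv:math/9811018.

\end{thebibliography}

\end{document}
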